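# Sum-of-Squares Requires Linear Degree for Sherrington–Kirkpatrick

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Sum-of-Squares (SoS) hierarchy is a general method for certifying bounds on random optimization problems. Ghosh, Jeronimo, Jones, Potechin and Rajendran showed that at degree $n^\delta$, for some small $\delta>0$, it does not improve the spectral bound on the Sherrington–Kirkpatrick Hamiltonian. We prove this at every degree $o(n)$, and show that it fails at every degree $\Omega(n)$.

We also prove two conjectures of the same authors. SoS of degree $n^{\Omega(\varepsilon)}$ cannot refute Planted Affine Planes with $n^{2-\varepsilon}$ random vectors, and it cannot refute the existence of a Boolean vector in a random subspace of $\mathbb R^n$ of dimension $n^{1/2+\varepsilon}$. The previous exponents were $3/2$ and $2/3$.

## 1 Introduction

The SoS hierarchy attaches to a polynomial optimization problem a sequence of semidefinite relaxations, indexed by a degree $D$. Constant degree corresponds to polynomial size, and linear degree to exponential size. For a random problem, the least degree at which SoS certifies a nontrivial bound is a basic measure of hardness.

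We determine this degree for the Sherrington–Kirkpatrick (SK) problem
$$\mathsf{OPT}(W)=\max_{x\in\{\pm1\}^n}x^\top Wx .$$
Here $W\sim \mathrm{GOE}(n)$, meaning $W=(A+A^\top)/\sqrt2$ for a matrix $A$ of independent standard Gaussians. The optimum is about $1.526\,n^{3/2}$ [Tal06], while the top eigenvalue certifies only $(2+o(1))n^{3/2}$. Let $\mathsf{SOS}_D(W)$ be the value of the degree-$D$ relaxation. Ghosh et al. [GJJPR20] proved that it stays at the spectral value for $D\le n^\delta$. The low-degree calculation of [BKW20] suggests that much more is true.

*How large must the degree be before SoS beats the spectral bound?*

**Our Results.** The degree must be linear.

**Theorem 1.1 (Main I).** *There are constants $c,C>0$ such that for every even $D=D(n)\in[2,n]$, w.h.p.*
$$\mathsf{SOS}_D(W)\ge\Big(2-C\big(\tfrac Dn\log\tfrac{2n}D\big)^{1/3}\Big)n^{3/2}.$$
*If $D\ge\delta n$ for a fixed $\delta>0$, then w.h.p. $\mathsf{SOS}_D(W)\le(2-c\delta^{2/3})n^{3/2}$. Hence $\mathsf{SOS}_D(W)=(2-o(1))n^{3/2}$ w.h.p. if and only if $D=o(n)$.*

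As in [GJJPR20], the proof goes through Planted Affine Planes (PAP). Given random $d_1,\dots,d_m\in\mathbb R^n$ of length about one, PAP asks for $v\in\{\pm1\}^n$ with $(d_u\cdot v)^2=1$ for all $u$. The related Planted Boolean Vector problem asks for a Boolean vector in a random $p$-dimensional subspace of $\mathbb R^n$. The next two theorems prove Conjectures 8.1 and 8.2 of [GJJPR20].

**Theorem 1.2 (Main II).** *Fix $0<\varepsilon\le1$ and $0<\delta<\varepsilon/3$. In both the Gaussian and Boolean settings, if $m\le n^{2-\varepsilon}$, then w.h.p. PAP has a feasible SoS solution of degree $n^\delta$.*

**Theorem 1.3 (Main III).** *Fix $0<\varepsilon\le1/2$ and $0<\delta<2\varepsilon/3$. If $p\ge n^{1/2+\varepsilon}$, then w.h.p. Planted Boolean Vector has an SoS solution of degree $n^\delta$ and value $1$.*

The exponent $2$ is optimal: for Gaussian vectors and $m>\binom n2$, the linear equations on degree-2 moments are almost surely inconsistent. If the constraints need only hold approximately, we get a larger degree.

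**Theorem 1.4.** *There is $c>0$ such that the following holds in the Gaussian setting. Let $m\ge n$, $0<\eta\le1/2$ and*
$$1\le k\le \frac{c\,n^2}{m\log(m/(n\eta))}.$$
*With probability at least $1-\eta-o(1)$, some degree-$2k$ pseudoexpectation on $(v,x)\in\{\pm1\}^{n+m}$ has $\frac1m\sum_u\widetilde{\mathbb E}(x_u-d_u\cdot v)^2\le\eta$.*

**Our Approach.** We use pseudocalibration [BHK+16] with a signal strength $\zeta$. At $\zeta=0$ the moment matrix is the identity. We construct an approximate inverse for it along the whole path up to $\zeta$ near $1$, so no eigenvalue can cross zero. The main work is to bound the power series of the inverse up to order about $n^2/m$.

**Summary of Related Work and Our Contributions.** SK lower bounds were proved at degree 2 in [MS16], degree 4 in [MRX20, KB21], degree 6 in [Kun20], and degree $n^\delta$ in [GJJPR20]. We know of no later improvement. The reduction from SK to random subspaces is from [MRX20]. PAP, its pseudocalibration, and the idea of projecting onto the constraints are from [GJJPR20], which treats $m\le n^{3/2-\varepsilon}$.

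For non-Gaussian component analysis, [DKPP24] obtains the optimal sample exponent at degree $(\log n)^{1/2-o(1)}$. Its nondegeneracy hypothesis excludes the two-point distribution of PAP. Low-degree evidence for the threshold $n^2$ appears in [GJJPR20, MW21]. Degree-2 PAP without the Boolean constraints is ellipsoid fitting, whose sharp threshold was found in [CPTX26, MW26, KS26].

Lemma 5.2 removes local terms iteratively, as in the perturbation theory of quantum spin systems [BHM10], and uses the tree estimate of [KP86]. Our passage from fixed order to large order is in the spirit of the polynomial method of [CGTV24]. The reduced polynomials of Section 7 are multiharmonic, as in [Kun20].

## 2 Technical Preliminaries

The letters $c,C$ denote positive absolute constants that may change between occurrences. "W.h.p." means with probability $1-o(1)$ as $n\to\infty$.

### 2.1 Problem statements

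Let $d_u=g_u/\sqrt n$, where the $g_{ui}$ are independent standard Gaussians (the *Gaussian setting*) or uniform signs (the *Boolean setting*). Let $\mathbf d$ be the $m\times n$ matrix with rows $d_u$, and put $y_u=d_u\cdot v$. PAP is the system $v_i^2=1$, $y_u^2=1$. This is the problem of [GJJPR20] after rescaling $v$. Since constraints can be dropped, we assume $m\ge n$.

Planted Boolean Vector asks for the maximum of $\frac1n x^\top\Pi_Vx$ over $x\in\{\pm1\}^n$. Here $\Pi_V$ projects onto a uniformly random $p$-dimensional subspace $V$.

### 2.2 Sum-of-Squares solutions

On a cube with coordinates $z_p$, the monomial $z^I$ has *level* $|I|$. Let $\mathcal P_k$ be the span of the monomials of level at most $k$. A degree-$2k$ pseudoexpectation is a linear functional $\widetilde{\mathbb E}$ on $\mathcal P_{2k}$ with $\widetilde{\mathbb E}1=1$ and $\widetilde{\mathbb E}f^2\ge0$ for $f\in\mathcal P_k$. It satisfies the constraint $q=0$ if $\widetilde{\mathbb E}[qf]=0$ whenever $\deg q+\deg f\le2k$.

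### 2.3 Power series

Let $F=\sum_tF_t\zeta^t$ be a formal series whose coefficients are numbers, matrices (with operator norm) or functions (with sup norm). Write $F^{\le T}$ for its truncation, and put $|F|_T=\sum_{t\le T}2^t\|F_t\|$. This seminorm is submultiplicative, and for $|\zeta|\le1$,
$$\|F^{\le T}G^{\le T}-(FG)^{\le T}\|\le2^{-T}|F|_T|G|_T.\tag{1}$$

### 2.4 Norm bounds

We use four known results.

**(F1)** With probability at least $1-2e^{-m}$, $\|\mathbf d\|\le C\sqrt{m/n}$.

**(F2)** The top $p$ eigenvectors of $W$ span a uniformly random subspace. W.h.p. its eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ all satisfy $|\lambda_j/\sqrt n-\gamma_j|\le n^{-1/2}$ [EYY12]. The $\gamma_j$ are the semicircle quantiles, so $2-\gamma_j\asymp(j/n)^{2/3}$.

**(F3)** [JX03] Let $Y_u$ be matrix martingale differences, let $\mathbb E_u$ condition on the past before step $u$, and put $\|Y\|_q=(\mathbb E\operatorname{tr}|Y|^q)^{1/q}$. For $2\le q<\infty$, $\|\sum_u Y_u\|_q$ is at most $C_q$ times
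$$\Big\|\Big(\sum\mathbb E_uY_u^\top Y_u\Big)^{1/2}\Big\|_q+\Big\|\Big(\sum\mathbb E_uY_uY_u^\top\Big)^{1/2}\Big\|_q+\Big(\sum\|Y_u\|_q^q\Big)^{1/q}.$$

**(F4)** [AMP20] Fix a simple bipartite graph on *squares* and *circles*, with no isolated vertices and with designated row and column vertices. Its graph matrix sums $\prod_{\text{edges}}g_{ui}$ over injective labellings of squares by $[n]$ and circles by $[m]$. Give a set of $a$ squares and $b$ circles weight $n^am^b$. W.h.p. the norm is at most $(\log n)^{O(1)}\sqrt{w/w'}$, where $w$ is the weight of all vertices and $w'$ is the least weight of a set separating row from column vertices.

## 3 Proof Strategy

We give each constraint a Boolean variable $x_u$, intended to equal $y_u$. The noisy planted posterior on $(v,x)$ is then an Ising model. Section 4 expresses its moment matrix and the inverse of that matrix through a family of *basic series*.

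Each basic series is a sum over multigraphs. We need three facts about these sums.

1. The coefficient of a multigraph is at most about $\prod_p\sqrt{\deg(p)!}$. The square root is what makes linear degree possible (Sections 5.1 and 5.2).
2. Apart from $O(k)$ roots, no vertex has degree one or two (Section 5.2).
3. At each fixed order in $\zeta$, the series has size $n^{O(k)}$ even when $m=n^2$ (Section 5.3).

The second moment of a coefficient is a polynomial in $m$ and $1/n$. The last two facts force many of its terms to vanish, and the first bounds the rest. In particular, we never need to know how the constants in the third fact depend on the order.

## 4 Pseudocalibration

### 4.1 The candidate solution

Take a finite set of *sites* and a symmetric matrix $E$ of indeterminates, including diagonal ones. Put $X=\mathrm{Id}+E$. With $z$ uniform on the cube, define the formal series
$$\mu(z)=(\det X)^{-1/2}e^{z^\top(\mathrm{Id}-X^{-1})z/2},\qquad Z=\mathbb E_z\mu,\qquad\langle f\rangle=\mathbb E_z[f\mu]/Z.$$
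Let $\mathsf M_k=(\langle z^Iz^{I'}\rangle)_{|I|,|I'|\le k}$. Let $P_k$ be the projection onto $\mathcal P_k$ that is orthogonal for the form $\langle fg\rangle$, with $P_{-1}=0$. It exists because $\mathsf M_k=\mathrm{Id}$ at $E=0$.

For PAP, the sites are squares $i\in[n]$ and circles $u\in[m]$, and $z=(v,x)$. We substitute
$$E_{ij}=0,\qquad E_{iu}=\zeta d_{ui},\qquad E_{uw}=\zeta^2(d_u\cdot d_w-\delta_{uw}).\tag2$$
Then $\det X=(1-\zeta^2)^m$, and for $s=(s_v,s_x)$,
$$s^\top X^{-1}z=s_v\cdot v+\frac{(s_x-\zeta\mathbf ds_v)\cdot(x-\zeta\mathbf dv)}{1-\zeta^2}.\tag3$$
Let $h_j$ be the monic Hermite polynomials. Mehler's formula gives
$$\mu=\prod_uK_\zeta(x_u,y_u),\qquad K_\zeta(x,y)=\sum_j\zeta^j\frac{h_j(x)h_j(y)}{j!}.$$

Put $Z_*=Z$ in the Gaussian setting and $Z_*=1$ in the Boolean setting. Let $T=\lfloor c_0n^2/m\rfloor$, where $c_0$ is fixed in Section 5.5. Our candidate is the linear functional
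$$\mathcal L_\zeta(f)=(Z_*\langle f\rangle)^{\le T}.$$
In the Gaussian setting, $\mathcal L_1$ restricted to functions of $v$ is the pseudocalibration of [GJJPR20].

### 4.2 A formula for the inverse

Let $I$ be a set of sites, $\sigma\in\{\pm1\}^I$, and $s$ a vector supported on $I$. Write $\mathbf 1_\sigma$ for the indicator of $z_I=\sigma$. Define
$$G_s=e^{s^\top X^{-1}z-s^\top X^{-1}s/2},\qquad G_{\lambda s}=\sum_a\lambda^aG_{s,a},$$
$$\Psi=\sum_b\lambda^b\Psi_b=G_{\lambda s}^{-1}\sum_l\lambda^l(P_l-P_{l-1})(\mathbf 1_\sigma G_s).$$
Then $G_{s,a}\in\mathcal P_a$ and $\Psi_b\in\mathcal P_b$.

**Definition 4.1.** The family $\mathfrak F_k$ of *basic series* consists of the products $Z_*^aS$, where $a\in\{-1,0,1\}$, $|I|\le2k$, and $S$ is one of the following:

- the coefficient of $z^{I'}$ in $\Psi_b$, where $|I'|\le b\le k$ and $s=\sigma-\sigma'$ with $\sigma'\in\{\pm1\}^I$;
- the derivative $\partial_{s_p}\Psi_0|_{s=0}=\langle\mathbf 1_\sigma(X^{-1}z)_p\rangle$, where $p\in I$. Here we set $I'=\emptyset$.

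The sites in $I\cup I'$ are the *roots*.

Put $H=(8m/k)^k$, with $H=1$ if $k=0$. For $1\le k\le n$ we have $\dim\mathcal P_k\le H$ and $|\mathfrak F_k|\le H^C$. Taking $s=0$ shows that every moment of degree at most $2k$ is a signed sum of at most $H^C$ basic series. The same holds for every coefficient of $P_lz^I$ with $l,|I|\le k$.

Let $U_j$ be the matrix whose columns are the coefficient vectors of $(1-P_{j-1})z^I$ for $|I|=j$. Let $Q_j$ be the Gram matrix of these polynomials.

**Lemma 4.2.** *For $s=\sigma-\sigma'$,*
$$\langle\mathbf 1_\sigma G_sf(z)\rangle=\langle\mathbf 1_{\sigma'}f(z+s)\rangle.\tag4$$
*Moreover $\mathsf M_k^{-1}=\sum_{j\le k}U_jQ_j^{-1}U_j^\top$, and column $I$ of $U_jQ_j^{-1}$ is the coefficient vector of*
$$2^{-j}\sum_{\sigma,\sigma'\in\{\pm1\}^I}\sigma^I\sum_{a+b\le j}G_{s,a}\Psi_b,\qquad s=\sigma-\sigma'.\tag5$$

*Proof.* If $z_I=\sigma$, then $z-s$ is in the cube and $\mu(z)G_s(z)=\mu(z-s)$. This gives (4). The formula for $\mathsf M_k^{-1}$ is block Gram–Schmidt. It shows that $U_jQ_j^{-1}$ consists of the level-$j$ columns of $\mathsf M_j^{-1}$.

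Put $g_I=2^{-j}\sum_{\sigma,\sigma'}\sigma^I\mathbf 1_\sigma G_{\sigma-\sigma'}$. Then $\mu g_I$ is $z^I$ times the average of $\mu$ over $z_I$. Hence $\langle g_Iz^{I'}\rangle=\mathbf 1[I=I']$ for $|I'|\le j$, and so $P_jg_I$ is column $I$ of $\mathsf M_j^{-1}$. By the definition of $\Psi$, it equals (5). ∎

## 5 Proving PSD-ness

The main estimate is the following. We prove it in Sections 5.1–5.4.

**Proposition 5.1.** *Let $S\in\mathfrak F_k$, with the substitution (2). If $1\le t+k\le n^2/m$, then*
$$\mathbb E\,S_t^2\le H^C\Big(\frac{Cm(t+k)}{n^2}\Big)^{t/4}.$$

### 5.1 Factoring an Ising weight

**Lemma 5.2.** *Let $w_p\in\{1,2,4,\dots\}$, $\Omega=\sum_pw_p$ and $\kappa=e^{-4}/64$. Let $J$ be complex symmetric, with*
$$\sum_q|J_{pq}|\sqrt{w_q}\le\kappa\sqrt{w_p}\quad\text{for all }p.$$
*Then multiplication by $\exp(\sum_{p<q}J_{pq}z_pz_q)$ factors as $LR$, where $L^{\pm1}$ never lower the level and $R^{\pm1}$ never raise it. All four operators have norm at most $e^\Omega$ on $L^2$ of the uniform measure.*

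*Proof.* We remove terms in stages. A site of large weight enters only through multiplication by $z_p$ until its own stage arrives.

Decompose an operator as $O=\sum_rO^{(r)}$, where $O^{(r)}$ changes the exponent of each $z_p$ by $r_p\in\{-1,0,1\}$. The norm $|O|=\sum_r\|O^{(r)}\|$ is submultiplicative, and $|z_p|=2$.

An *interaction* is a sum $\Phi(\tau)=\sum_{S\ne\emptyset}\Phi_S(\tau)$, continuous in $\tau\in[0,1]$, where $\Phi_S$ acts on the sites in $S$ and changes the level by even amounts. Write $|\Phi_S|=\max_\tau|\Phi_S(\tau)|$. Let $\mathcal U_\Phi$ solve $\dot{\mathcal U}=\Phi\,\mathcal U$ with $\mathcal U(0)=1$.

At scale $\Lambda\in\{1,2,4,\dots\}$, call $q$ *light* if $w_q\le\Lambda$ and *heavy* otherwise. Define
$$\theta_\Lambda(S)=\prod_{q\in S\text{ light}}e^{2w_q/\Lambda}\prod_{q\in S\text{ heavy}}e^2\sqrt{w_q/\Lambda}.$$
Call $\Phi$ *$\Lambda$-admissible* if each term commutes with every heavy $z_q$ and
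$$\sum_{S\ni p}|\Phi_S|\,\theta_\Lambda(S)\le\frac{w_p}{16\Lambda}\quad\text{for all }p.\tag6$$
The constant interaction with terms $J_{pq}z_pz_q$ is $1$-admissible.

*One stage.* Let $\Phi$ be $\Lambda$-admissible, and let $h(S)$ count the heavy sites of $S$. Collect the terms with $h(S)\ge2$ in $\Phi^0$. In every other term, put the components with $\sum_{q\text{ light}}r_q>0$ into $\Phi^+$ and the rest into $\Phi^-$.

One heavy site changes the level by at most one, and the total change is even. So $\Phi^+$ never lowers the level and $\Phi^-$ never raises it. Their terms still commute with the heavy $z_q$.

Put $L(\tau)=\mathcal U_{\Phi^+}(\tau)$ and $R(\tau)=\mathcal U_{\Phi^-}(1)\,\mathcal U_{\Phi^-}(\tau)^{-1}$. Variation of constants, applied twice, gives
$$\mathcal U_\Phi(1)=L(1)\,\mathcal U_{\Phi'}(1)\,R(0),\qquad\Phi'=R\big[L^{-1}(\Phi^-+\Phi^0)L-\Phi^-\big]R^{-1}.$$
We claim that $\Phi'$ is $2\Lambda$-admissible.

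Expand both conjugations in time-ordered series. Then $\Phi'$ is $\Phi^0$ plus nested commutators of terms supported on $S_0,\dots,S_j$, with $j\ge1$. Assign each commutator to $\bigcup_i S_i$. The total norm for a given tuple is at most
$$\sum_{j_1+j_2=j}\frac{2^j}{j_1!\,j_2!}\prod_i|\Phi_{S_i}|=\frac{4^j}{j!}\prod_i|\Phi_{S_i}|.$$
Terms with no common light site commute. So only tuples that are connected through shared light sites contribute.

Put $\delta(S)=\sum_{q\in S\text{ light}}w_q/\Lambda$ and $a(S)=|\Phi_S|\theta_\Lambda(S)e^{-\delta(S)}$. Then $|\Phi_S|\theta_{2\Lambda}(S)=2^{-h(S)/2}a(S)$, and $\theta_{2\Lambda}$ is submultiplicative over unions. Root each tuple at a set containing $p$, and use $2(j+1)4^j\le16^j$ for $j\ge1$. The terms of $\Phi^0$ gain a factor $1/2$ from $h(S)\ge2$. We obtain
$$\sum_{S\ni p}|\Phi'_S|\,\theta_{2\Lambda}(S)\le\frac12\sum_{S_0\ni p}a(S_0)\,\mathcal T(S_0),$$
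where
$$\mathcal T(S_0)=\sum_{j\ge0}\frac1{j!}\sum_{\substack{S_1,\dots,S_j:\\(S_0,\dots,S_j)\text{ connected}}}\ \prod_{i=1}^j16a(S_i).$$

Bound connectedness by a sum over spanning trees. The contribution $\mathcal T_l$ of trees of depth at most $l$ satisfies $\mathcal T_0=1$ and
$$\mathcal T_{l+1}(S_0)\le\exp\Big(\sum_{q\in S_0\text{ light}}\ \sum_{S\ni q}16a(S)\mathcal T_l(S)\Big).$$
By (6) and induction, $\mathcal T_l(S_0)\le e^{\delta(S_0)}$ for all $l$. This proves the claim.

*All stages.* By (6), the interaction at scale $\Lambda$ has total norm at most $\Omega/(16\Lambda)$. So the middle factor tends to $1$. The products of the left and right factors converge, as do their inverses, with norms at most $e^{\Omega/8}$. ∎

### 5.2 The coefficient of a single graph

Write a basic series as $S=\sum_\alpha c_\alpha E^\alpha$, over multigraphs $\alpha$ on the sites. A loop adds two to the degree. Let $|\alpha|$ be the number of edges, and put $\alpha!=\prod_{p\le q}\alpha_{pq}!$.

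**Lemma 5.3.** *Let $S\in\mathfrak F_k$.*

1. *The coefficient $c_\alpha$ is unchanged by relabelling non-root sites or deleting isolated non-root sites.*
2. *If a non-root site has degree $1$ or $2$, then $c_\alpha=0$.*
3. *$|c_\alpha|\le C^{|\alpha|+k}\prod_p\sqrt{\deg_\alpha(p)!}\,\big/\,\alpha!$.*

*Proof.* Invariance under relabelling is clear. Fix a non-root site $p$. Scale $E_{pq}$ by $\epsilon$ for $q\ne p$, and $E_{pp}$ by $\epsilon^2$. Use bars for the system without $p$. For parts 1 and 2 it suffices to show $S=\bar S+O(\epsilon^3)$.

Let $\chi=(X_{qp})_{q\ne p}$, and define
$$\varphi(z)=\chi^\top\bar X^{-1}\bar z=O(\epsilon),\qquad\nu=X_{pp}-\chi^\top\bar X^{-1}\chi=1+O(\epsilon^2),\qquad\xi=z_p-\varphi(z).$$
By the Schur complement formula, $\mu=\bar\mu\,\nu^{-1/2}e^{(1-\xi^2/\nu)/2}$. Its average over $z_p$ is
$$\bar\mu\cdot\nu^{-1/2}e^{(1-1/\nu)/2}\cdot\cosh(\varphi/\nu)e^{-\varphi^2/(2\nu)}=\bar\mu\,(1+O(\epsilon^4)).$$
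So $Z=\bar Z+O(\epsilon^4)$. Given $\bar z$, the mean of $\xi$ is $\tanh(\varphi/\nu)-\varphi=O(\epsilon^3)$, and the mean of $\xi^2$ is $1+O(\epsilon^2)$.

It follows that for functions $f_0,f_1$ of $\bar z$ with $f_1=O(\epsilon)$,
$$P_l(f_0+\xi f_1)=\bar P_lf_0+\xi\bar P_{l-1}f_1+O(\epsilon^3).\tag7$$
Indeed, the residual pairs to $O(\epsilon^3)$ with all of $\mathcal P_l=\bar{\mathcal P}_l+\xi\bar{\mathcal P}_{l-1}$.

Put $\beta=-\varphi(s)=O(\epsilon)$. Since $\xi^2=1+O(\epsilon)$,
$$G_{\lambda s}=\bar G_{\lambda s}\,e^{(\lambda\beta\xi-\lambda^2\beta^2/2)/\nu}=\bar G_{\lambda s}(1+\lambda\beta\xi)+O(\epsilon^3).$$
By (7), the sum over $l$ in the definition of $\Psi$ acquires the same factor $1+\lambda\beta\xi$. The factors cancel, so $\Psi=\bar\Psi+O(\epsilon^3)$, identically in $s$.

For part 3, keep only the roots and the vertices of $\alpha$, and set the variables absent from $\alpha$ to zero. Let $w_p$ be the least power of two that is at least $\max(1,\deg_\alpha p)$. Then $\Omega\le4|\alpha|+3k$. Consider the complex polydisc
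$$|E_{pq}|\le\frac\kappa2\cdot\frac{\alpha_{pq}}{\sqrt{w_pw_q}}.$$
There $\sum_q|E_{pq}|\sqrt{w_q}\le\frac\kappa2\sqrt{w_p}$. By the Neumann series, $J=\mathrm{Id}-X^{-1}$ satisfies the hypothesis of Lemma 5.2.

Let $\Pi_l$ be Fourier truncation at level $l$. The compression of $LR$ to $\mathcal P_l$ is $(\Pi_lL\Pi_l)(\Pi_lR\Pi_l)$, which is invertible. Hence $P_l$ is holomorphic on the polydisc and equals $R^{-1}\Pi_lR$, so $\|P_l\|\le e^{2\Omega}$. The case $l=0$ of the compression gives $|Z|^{\pm1}\le e^{C\Omega}$, because the determinant and the diagonal of $J$ contribute only $e^{O(\Omega)}$.

Also $\sum_q|(X^{-1})_{pq}|\le2\sqrt{w_p}$. So $|G_{\lambda s}|^{\pm1}\le e^{C\Omega}$ when $|\lambda|\le1$ and $\|s\|_\infty\le2$. Cauchy's estimate in $\lambda$ and $s$ gives $|S|\le e^{C\Omega}$ on the polydisc. Cauchy's estimate in $E$ then gives
$$|c_\alpha|\le C^{|\alpha|+k}\prod_pw_p^{\deg_\alpha(p)/2}\Big/\prod_{p\le q}\alpha_{pq}^{\alpha_{pq}}.$$
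Part 3 follows from $j!\le j^j\le e^jj!$. ∎

### 5.3 Bounds at fixed order

In this subsection $n\to\infty$ and $n\le m\le n^2$. Write $Y\prec n^a$ if $\mathbb E|Y|^q\le n^{aq+o(1)}$ for every fixed $q$. For a series of operators, this refers to the norm of each fixed coefficient on each fixed level. All bounds are uniform in $u$, so they survive a maximum over $u$.

**Lemma 5.4.** *For fixed $k$ and $S\in\mathfrak F_k$, we have $S\prec n^{Ck}$. The constant $C$ depends neither on $k$ nor on the order.*

*Proof.* **Step 1: change of basis.** Let $\bar K=\mathbb E_{x_u,d_u}K_\zeta(x_u,y_u)$. It does not depend on $v$, and it equals $1$ in the Gaussian setting. Put $\xi_u=x_u-\zeta y_u$.

Identify the functions $v^I\xi^{I'}$ with the standard basis of $L^2(\{\pm1\}^n)\otimes(\mathbb R^2)^{\otimes m}$, with level $|I|+|I'|$. Their Gram operator under $\mu/\bar K^m$ is $\Gamma=\prod_u(1+\Delta_u(y_u))$. Here $\Delta_u$ acts on the $u$-th copy of $\mathbb R^2$, with entries
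$$\Delta^{ab}(y)=\mathbb E_x\big[K_\zeta(x,y)(x-\zeta y)^{a+b}\big]/\bar K-\delta_{ab},\qquad a,b\in\{0,1\}.$$

Let $\Gamma_k$ be the compression to levels at most $k$. It suffices to prove $\Gamma_k^{\pm1}\prec n^{Ck}$ for all fixed $k\ge0$. Indeed, the change of basis on $\mathcal P_k$ and its inverse are $\prec n^{Ck}$, and $\Gamma_0=Z/\bar K^m$. This gives $Z_*^{\pm1}\prec1$ and $\mathsf M_k^{\pm1}\prec n^{Ck}$. Equations (3) and (4) then bound every basic series.

We record the form of $\Delta$, dropping the index $u$. In the Gaussian setting let
$$\phi_l=h_l(y)=\sum_{i_1,\dots,i_l}{:}d_{i_1}\cdots d_{i_l}{:}\;v_{i_1}\cdots v_{i_l},$$
where the colons denote the Wick product. In the Boolean setting let $\phi_l$ be the sum of ordinary products over distinct indices. There $y\phi_l=\phi_{l+1}+l(1-\frac{l-1}n)\phi_{l-1}$. So $h_l(y)-\phi_l$ is a combination of lower $\phi_j$ with coefficients $O(1/n)$.

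Since $h_2(1)=0$, in both settings:

- $\Delta=O(\zeta)$, and $\Delta^{ab}$ has the parity of $a+b$ in $y$.
- Each coefficient of $\Delta^{00}$ is a bounded combination of $n^{-1}\phi_2$ and the $\phi_l$ with $l\ge4$.
- Each coefficient of $\Delta^{10}$ is a bounded combination of $n^{-1}\phi_1$ and the $\phi_l$ with $l\ge3$.

**Step 2: adding one sample.** We construct $R_u=1+O(\zeta)$ with $R_u^\top R_u=\prod_{w\le u}(1+\Delta_w(y_w))$. It never raises the level, changes it by even amounts, and acts trivially on the copies of $\mathbb R^2$ after the $u$-th. Start with $R_0=1$. A superscript $0$ denotes the level-preserving part.

Put $\hat v_i=R_{u-1}v_iR_{u-1}^{-1}$. This operator is symmetric, since $R_{u-1}^\top R_{u-1}$ commutes with $v_i$. It raises the level by at most one and changes its parity. Thus, if $a_i$ is the lowering part of $v_i$,
$$\hat v_i=A_i+A_i^\top,\qquad A_i^\top=R^0_{u-1}\,a_i^\top\,(R^0_{u-1})^{-1}.\tag8$$
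Let $\Delta=\Delta_u(\sum_id_{ui}\hat v_i)$. Solve $\Xi_u=\mathcal D(\Delta-\Xi_u^\top\Xi_u)$ order by order, where $\mathcal D$ keeps the lowering part and half of the level-preserving part. Then $(1+\Xi_u)^\top(1+\Xi_u)=1+\Delta$. Set $R_u=(1+\Xi_u)R_{u-1}$.

Split the coefficients of $\Delta$ into components according to their change of level. By induction on the order, each coefficient of $\Xi_u$ is a bounded combination of products of these components, *in which the rightmost factor does not raise the level*.

**Step 3: the size of one step.** We show $R_u^0\prec1$ by induction on the order $t$, for all levels at once. Order $0$ is trivial. Assume the bound below order $t$; it then also holds for $(R_u^0)^{-1}$.

By (8), each coefficient of $\hat v_i$ below order $t$ is a bounded sum of *letters*. A letter is $Ba_iB'$ (lowering) or $Ba_i^\top B'$ (raising), where $B,B'\prec1$ preserve the level and depend on neither $i$ nor $d_u$. On level $l$,
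$$\sum_ia_i^\top a_i\preceq l,\qquad\sum_ia_ia_i^\top\preceq n.\tag9$$
In particular $\|\sum_id_{ui}a_i\|\le\|d_u\|\sqrt l$. So $\Xi_u\prec1$ through order $t$.

Let $\omega$ be a coefficient of $\Xi_u^0$ of order at most $t$; it is symmetric. Let $\mathbb E_u$ average over $d_u$. By parity, $\mathbb E_u\omega$ and $\mathbb E_u\omega^2$ are block diagonal in the $u$-th copy of $\mathbb R^2$. We claim that
$$(\mathbb E_u\omega)^{00}\prec n^{-2},\qquad(\mathbb E_u\omega^2)^{00}\prec n^{-2}.\tag{10}$$

Expand these blocks into products of letters. Each product has equally many raising and lowering letters, say $r$ of each. Its rightmost factor is a $\phi_l$ from $\Delta^{00}$ or $\Delta^{10}$.

Now expand $\mathbb E_u$ in cumulants. This gives a bounded sum over partitions of the letters into groups of even size. Each group shares one summed index, and each partition has weight $O(n^{-r})$. The letters of the rightmost $\phi_l$ lie in different groups, by Wick ordering or by distinctness.

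Read the product from right to left, storing the index of each open group in an auxiliary register.

- The first letter $O_i$ of a group acts as $\psi\mapsto\sum_i e_i\otimes O_i\psi$.
- The last letter acts as $\sum_i e_i\otimes\psi_i\mapsto\sum_i O_i\psi_i$.
- The other letters act block diagonally. Distinctness of indices is an orthogonal projection on the registers.

By (9), all these maps are $\prec1$, except that first raising letters and last lowering letters are $\prec\sqrt n$. Suppose $o$ groups begin with a lowering letter. There are at most $r$ groups, so there are at most $r-o$ letters of each exceptional kind. The term is therefore $\prec n^{-o}$.

The rightmost factor does not raise the level. So at least $l/2$ of its letters lower if it comes from $\Delta^{00}$, and at least $(l+1)/2$ do if it comes from $\Delta^{10}$. Hence $o\ge2$, except for $n^{-1}\phi_2$ and $n^{-1}\phi_1$, where $o\ge1$. This proves (10).

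**Step 4: summing the steps.** We have $R_u^0-R_{u-1}^0=\Xi_u^0R_{u-1}^0$. At order $t$, this is a bounded sum of terms $\omega B$, where $B\prec1$ is a lower-order coefficient of $R^0_{u-1}$.

Let $N_u$ project onto the basis vectors containing $\xi_u$. It commutes with $B$. By (10), the conditional mean and both conditional second moments of $\omega B$ have the form $O_u+N_uO_u'N_u$, with $O_u\prec n^{-2}$ and $O_u'\prec1$. Since $m\le n^2$, and $\sum_uN_u\preceq l$ on level $l$, their sums over $u$ are $\prec1$.

Each level has dimension polynomial in $n$. So (F3), with arbitrarily large fixed $q$, gives $R_u^0\prec1$ at order $t$. This closes the induction.

Finally, split each factor of $R_m=(1+\Xi_m)\cdots(1+\Xi_1)$ into its level-preserving and lowering parts. On levels at most $k$, a nonzero product has at most $k$ lowering factors. The stretches between them have the form $R^0_u(R^0_w)^{-1}\prec1$. Hence $R_m\prec n^{2k}$ on these levels, and the same argument applies to $R_m^{-1}$. Since $R_m$ maps these levels into themselves, $\Gamma_k^{\pm1}\prec n^{4k}$. ∎

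### 5.4 Proof of Proposition 5.1

Put $\tilde E_{ij}=0$, $\tilde E_{iu}=g_{ui}$ and $\tilde E_{uw}=\sum_i(g_{ui}g_{wi}-\delta_{uw})$. Then
$$n^t\,\mathbb ES_t^2=\sum_{\alpha,\alpha'}c_\alpha c_{\alpha'}\,\mathbb E[\tilde E^\alpha\tilde E^{\alpha'}],$$
where the circle degrees in each graph sum to $t$. Expand each circle–circle edge as a sum over squares. Group the terms by the non-root sites that they use. If there are $r_0$ root circles and $j_0$ root squares, Lemma 5.3(1) gives
$$n^t\,\mathbb ES_t^2=\sum_{r,j}\pi_{r,j}\binom{m-r_0}r\binom{n-j_0}j,\tag{11}$$
where $r\le2t$ and the $\pi_{r,j}$ do not depend on $m$ or $n$.

*Vanishing.* We claim that $\pi_{r,j}\ne0$ implies
$$j\le t/2\qquad\text{and}\qquad2r+j\le t+Ck.\tag{12}$$
In a nonzero term, each square occurs in an even number of the $2t$ factors $g$. If a non-root square occurred exactly twice, Lemma 5.3(2) would place both occurrences in one factor $g_{ui}g_{wi}-\delta_{uw}$. That factor has mean zero and is independent of the others. So every non-root square that is used occurs at least four times, and $j\le t/2$.

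For the second inequality, let $b$ be the largest value of $2r+j$ with $\pi_{r,j}\ne0$. Keep $k,t$ fixed, take $m=\lfloor\theta n^2\rfloor$, and let $n\to\infty$. The right side of (11), divided by $n^b$, tends to a nonzero polynomial in $\theta$. Choose $\theta\in(0,1)$ where it does not vanish. Lemma 5.4 gives $b\le t+Ck$.

*Size.* We claim that
$$|\pi_{r,j}|\le C^{t+k}(t+k)^t.\tag{13}$$
Work in the system consisting of the roots, $r$ other circles and $j$ other squares. It has $O(t+k)$ sites, of which $n_0$ are squares.

In the Gaussian setting, every expanded product has nonnegative expectation by Wick's formula. Its Boolean expectation lies between zero and the Gaussian one. So by Lemma 5.3(3), it suffices to bound the Gaussian $L^2$ norm of $\sum_\delta Y_\delta$, where $\delta$ ranges over at most $C^{t+k}$ degree sequences and
$$Y_\delta=\prod_p\sqrt{\delta_p!}\sum_{\deg\alpha=\delta}\frac{\tilde E^\alpha}{\alpha!\,2^{\#\text{loops}(\alpha)}}.$$
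The inner sum is the coefficient of $a^\delta$ in $\exp(a^\top\tilde Ea/2)$. Let $\gamma\sim N(0,\mathrm{Id}_{n_0})$, and put $\tilde h_l(y)=\mathbb E(y+\mathrm i\sqrt{n_0}\,\gamma')^l$ for a standard Gaussian $\gamma'$. The Hermite generating function gives
$$Y_\delta=\mathbb E_\gamma\prod_i\frac{h_{\delta_i}(\gamma_i)}{\sqrt{\delta_i!}}\prod_u\frac{\tilde h_{\delta_u}(g_u\cdot\gamma)}{\sqrt{\delta_u!}}.$$
By Jensen's inequality, $\mathbb E_g\tilde h_l(g_u\cdot\gamma)^2\le2^ll!(\|\gamma\|^2+n_0)^l$. Cauchy–Schwarz in $\gamma$ now gives
$$\mathbb EY_\delta^2\le2^t\,\mathbb E(\|\gamma\|^2+n_0)^t\le(C(t+k))^t,$$
which proves (13).

*Summation.* Put $\rho=(t+k)/n$ and $\beta=m(t+k)/n^2$, so $\rho\le\beta\le1$. Then
$$\binom nj\le e^{t+k}\rho^{-j},\qquad\binom mr\le e^{t+k}(\beta/\rho^2)^r.$$
So the pair $(r,j)$ contributes at most $C^{t+k}\beta^r\rho^{t-j-2r}$ to $\mathbb ES_t^2$. By (12), $h=t-j-2r+Ck$ is nonnegative and $r+h\ge(t-j)/2\ge t/4$. Therefore
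$$\beta^r\rho^{t-j-2r}\le\rho^{-Ck}\beta^{r+h}\le H^C\beta^{t/4}.$$
There are at most $C^t$ pairs, and the proposition follows. ∎

### 5.5 Finishing the proof

Fix $c_0$ so small that Proposition 5.1 gives $\|S_t\|_{L^2}\le H^C4^{-t}$ for $t,k\le T$. Then $|S|_T$ has $L^2$ norm at most $2H^C$.

Call an instance *$\Theta$-good* if the bound in (F1) holds and $|S|_T\le\Theta$ for all $S\in\mathfrak F_k$. For $k\ge1$, a union bound gives
$$\Pr[\text{not }\Theta\text{-good}]\le H^C/\Theta+2e^{-m}.\tag{14}$$

**Proposition 5.5.** *There is a constant $C_*$ with the following property. Let $2\le2k\le T$, $\Theta\ge H$ and $0\le\zeta_0<1$. If the instance is $\Theta$-good and $\Theta^{C_*}\le(1-\zeta_0)^k2^T$, then $\mathcal L_{\zeta_0}(f^2)>0$ for every nonzero $f\in\mathcal P_k$.*

*Proof.* Let $M=Z_*\mathsf M_k$ and $B=(1-\zeta^2)^kM^{-1}$. Goodness gives $|M|_T\le\Theta^C$ and $|U_j|_T\le\Theta^C$.

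By (3) and (F1), $\beta=|(1-\zeta^2)X^{-1}|_T\le Cm/n$. The series $(1-\zeta^2)^aG_{s,a}$ is the coefficient of $\lambda^a$ in
$$\exp\Big(\lambda(1-\zeta^2)s^\top X^{-1}z-\tfrac{\lambda^2}2(1-\zeta^2)^2s^\top X^{-1}s\Big).$$
In (5) we have $\|s\|\le2\sqrt k$, $\|z\|\le\sqrt{2m}$ and $a\le k$. Majorize the exponential and evaluate at $\lambda=\sqrt{k/m}/\beta$. This gives
$$|(1-\zeta^2)^aG_{s,a}|_T\le(\beta\sqrt{m/k})^ke^{Ck}\le H^C.$$
Lemma 4.2 now gives $|B|_T\le\Theta^C$. By (1), for $0\le\zeta\le\zeta_0$ and $C_*$ large enough,
$$\|M^{\le T}B^{\le T}-(1-\zeta^2)^k\,\mathrm{Id}\|\le2^{-T}\Theta^C<(1-\zeta^2)^k.$$
So the real symmetric matrix $M^{\le T}(\zeta)$ is invertible throughout $[0,\zeta_0]$. It is the identity at $0$, so by continuity it is positive definite at $\zeta_0$. There it is the moment matrix of $\mathcal L_{\zeta_0}$. ∎

*Proof of Theorem 1.4.* The hypothesis on $k$ forces $n^2/m\to\infty$. Take $\zeta_0=1-\eta^2/20$ and $\Theta=2^{T/(2C_*)}$, and write $\mathcal L=\mathcal L_{\zeta_0}$. We have
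$$\log H+k\log(20/\eta^2)\le Cc\log(1/c)\,T.$$
So for small $c$, Proposition 5.5 applies to every good instance. By (14), bad instances have probability at most $\Theta^{-1/2}$.

Let $f=\frac1m\sum_u(x_u-y_u)^2$. Under the density $K_\zeta$, the pair $(x,y)$ has $y\sim N(\zeta x,1-\zeta^2)$ given $x$. Hence the average of the series $Z\langle f\rangle$ over $\mathbf d$ is $2(1-\zeta)$, and $\mathbb E\,\mathcal Lf=\eta^2/10$.

By Hölder's inequality and the $L^2$ bound on the moments,
$$\mathbb E\big[|\mathcal Lf|;\text{ bad}\big]\le H^C\Theta^{-1/8}\le\eta^2/10.$$
On good instances $\mathcal Lf\ge0$. By Markov's inequality, with probability at least $1-\eta-o(1)$ the instance is good and $\mathcal Lf\le\eta/2$.

Finally, Proposition 5.1 with $k=0$ gives $\mathbb E|\mathcal L1-1|\le\sum_{t=1}^T(Cmt/n^2)^{t/8}=o(1)$. So $\widetilde{\mathbb E}=\mathcal L/\mathcal L1$ has the required properties. ∎

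## 6 Sherrington–Kirkpatrick Lower Bounds

*Proof of Theorem 1.1.* Let $V$ be the span of the top $p$ eigenvectors of $W$.

*Lower bound.* We use the reduction of [MRX20]. Put $\eta=C_1(\frac Dn\log\frac{2n}D)^{1/3}$ for a large constant $C_1$. We may assume $\eta\le1/4$, since otherwise the claim is trivial for large $C$. Take $p=\lceil\eta^{3/2}n\rceil$.

Theorem 1.4 applies in dimension $p$ with $n$ samples and $k=D/2$. The column span of the $n\times p$ matrix $\mathbf d$ has the law of $V$, so we identify the two. The difference $\|x-\mathbf dv\|^2-\|\Pi_{V^\perp}x\|^2$ is a sum of squares of linear forms. Thus, with probability at least $3/4-o(1)$, some degree-$D$ pseudoexpectation has $\widetilde{\mathbb E}\|\Pi_{V^\perp}x\|^2\le\eta n$. By (F2),
$$\widetilde{\mathbb E}\,x^\top Wx\ge\lambda_pn-2\|W\|\eta n\ge(2-C\eta)n^{3/2}.$$

This bounds the median of $\mathsf{SOS}_D(W)$. Every feasible second-moment matrix has Frobenius norm at most $n$, so $\mathsf{SOS}_D$ is a $\sqrt2n$-Lipschitz function of $A$. By Gaussian concentration, it falls $\eta n^{3/2}$ below its median with probability at most $e^{-\eta^2n/4}=o(1)$.

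*Upper bound.* Partition $[n]$ into blocks $S$ of size between $D/6$ and $D/2$, and take $p=\lfloor D/12\rfloor$. The coordinate projection $V_S$ of $V$ is a uniformly random $p$-dimensional subspace of $\mathbb R^S$.

For a fixed sign vector $x_S$, the ratio $\operatorname{dist}(x_S,V_S)^2/|S|$ has law $\mathrm{Beta}(\frac{|S|-p}2,\frac p2)$. It is at most $\gamma$ with probability at most $(C\gamma^{1/4})^{|S|}$. For a small absolute $\gamma$, a union bound shows that w.h.p.
$$\operatorname{dist}(x_S,V_S)^2-\gamma|S|\ge0\quad\text{for all }S\text{ and all }x_S\in\{\pm1\}^S.$$
A nonnegative function of at most $D/2$ Boolean variables is the square of an element of $\mathcal P_{D/2}$. Also $\|\Pi_{V^\perp}x\|^2\ge\sum_S\operatorname{dist}(x_S,V_S)^2$ as quadratic forms. So every degree-$D$ pseudoexpectation has $\widetilde{\mathbb E}\|\Pi_{V^\perp}x\|^2\ge\gamma n$. By (F2),
$$\widetilde{\mathbb E}\,x^\top Wx\le\lambda_1n-(\lambda_1-\lambda_{p+1})\gamma n\le(2-c\delta^{2/3})n^{3/2}.\qquad∎$$

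*Proof of Theorem 1.3, assuming Theorem 1.2.* Passing to a random subspace of $V$, we may take $p=\lceil n^{1/2+\varepsilon}\rceil$. Realize $V$ as the column span of a Gaussian $n\times p$ matrix $\mathbf d$. With $\varepsilon'=4\varepsilon/(1+2\varepsilon)$, we have $n\le p^{2-\varepsilon'}$ and $p^{\varepsilon'}\ge n^{2\varepsilon}$. So Theorem 1.2 gives a PAP solution of degree $n^\delta$. Substituting $x=\mathbf dv$ gives a Boolean pseudoexpectation of the same degree with value $1$. ∎

## 7 Satisfying the Constraints Exactly

We now prove Theorem 1.2. We may take $m=\lfloor n^{2-\varepsilon}\rfloor$ and $k=\lceil n^\delta\rceil$. Put $\eta=n^{-C_2k^2}$ for a large constant $C_2$, and let $\mathcal L=\mathcal L_{1-\eta}$. Constants called $C$ do not depend on $C_2$.

W.h.p. the instance is $n^{Ck}$-good. Since $k^3\log n=o(T)$, we have $2^{-T}\le\eta$, and Proposition 5.5 shows that $\|f\|_{\mathcal L}=\mathcal L(f^2)^{1/2}$ is a norm on $\mathcal P_k$.

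Give $\mathbb R[v]$ the inner product in which $\|1\|=1$ and $\partial_i$ is adjoint to multiplication by $v_i$. In degree at most $2k$, its norm agrees with the coefficient norm up to a factor $n^{Ck}$.

Let $B_i=e_ie_i^\top$, and let $B_u$ be the off-diagonal part of $d_ud_u^\top$. Put $q_p=v^\top B_pv$, $b_i=1$ and $b_u=1-\|d_u\|^2$. The polynomials $q_p-b_p$ span the same space as the PAP constraints. Define
$$\mathcal J_l=\Big\{\sum_p(q_p-b_p)f_p:\ \deg f_p\le l-2\Big\}.$$
We will make $\mathcal L$ vanish on $\mathcal J_{2k}$ by a correction too small to destroy positivity.

### 7.1 The constraints are well conditioned

**Lemma 7.1.** *W.h.p., every $F\in\mathcal J_l$ with $l\le2k$ has a representation with $(\sum_p\|f_p\|^2)^{1/2}\le n^{Cl}\|F\|$.*

*Proof.* We first bound two matrices. The Gram matrix $(\operatorname{tr}B_pB_{p'})$ has diagonal $1+o(1)$. Its only other nonzero entries are $\sum_{i\ne j}d_{ui}d_{uj}d_{wi}d_{wj}$ for $u\ne w$. By (F4), they form a matrix of norm $\tilde O(\sqrt m/n)$. So the Gram matrix is $\succeq\frac12\mathrm{Id}$.

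Next let $\mathcal B[(p,a),(p',b)]=(B_{p'}B_p)_{ab}$. The blocks with $p=p'$ are PSD. The remainder is a sum of the following graph matrices and the transpose of the first, where distinct letters denote distinct indices.

| Row, column | Entry | Minimum separator | Norm by (F4) |
|---|---|---|---|
| $(i,a),(u,i)$ | $d_{ua}d_{ui}$ | $\{i,a\}$ | $\tilde O(\sqrt m/n)$ |
| $(u,a),(w,b)$ | $\sum_jd_{wa}d_{wj}d_{uj}d_{ub}$ | $\{u,a\}$ | $\tilde O(\sqrt m/n)$ |
| $(u,a),(w,a)$ | $\sum_jd_{wa}d_{wj}d_{uj}d_{ua}$ | $\{a,j\}$ | $\tilde O(m/n^2)$ |

Hence $\mathcal B\succeq-o(1/k)\,\mathrm{Id}$.

We now use a Bochner-type identity. Let the $f_p$ be homogeneous of degree $l-2$. Suppose the tuple $(f_p)$ is orthogonal to all the trivial relations $h\,(q_{p'}e_p-q_pe_{p'})$. Writing $*$ for the adjoint, this says $q_{p'}^*f_p=q_p^*f_{p'}$. Since
$$[q_p^*,q_{p'}]=2\operatorname{tr}B_pB_{p'}+4v^\top B_{p'}B_p\,\partial,$$
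we obtain
$$\Big\|\sum_pq_pf_p\Big\|^2=\sum_{p,p'}\|q_{p'}^*f_p\|^2+2\sum_{p,p'}\operatorname{tr}(B_pB_{p'})(f_p,f_{p'})+4\sum\mathcal B[(p,a),(p',b)](\partial_af_p,\partial_bf_{p'}).$$
As $\sum_a\|\partial_af_p\|^2=(l-2)\|f_p\|^2$, the right side is at least $\frac12\sum_p\|f_p\|^2$.

Take any representation of $F$. By adding relations $h\,((q_{p'}-b_{p'})e_p-(q_p-b_p)e_{p'})$, make the degree-$(l-2)$ part of its multipliers orthogonal to the trivial relations. That part now has norm at most $\sqrt2\|F\|$. Subtracting its contribution leaves an element of $\mathcal J_{l-1}$ of norm at most $n^C\|F\|$. Induct on $l$. ∎

### 7.2 Truncation error

**Lemma 7.2.** *For $F\in\mathcal J_{2k}$, we have $|\mathcal LF|\le\eta\,n^{Ck}\|F\|$.*

*Proof.* By (3), for $|I|\le2k-1$,
$$Z_*\langle(x_u-y_u)z^I\rangle=(1-\zeta)\Big[(1+\zeta)Z_*\langle(X^{-1}z)_uz^I\rangle-Z_*\langle y_uz^I\rangle\Big].$$
The bracket is a combination of basic series and has seminorm at most $n^{Ck}$. By (1), $|\mathcal L((x_u-y_u)z^I)|\le\eta n^{Ck}$. On the cube, $v_i^2-1=0$ and $y_u^2-1=(y_u-x_u)(y_u+x_u)$. Now apply Lemma 7.1. ∎

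### 7.3 Positivity modulo the constraints

Call $F\in\mathbb R[v]$ *reduced* if each homogeneous part $F_j$ is orthogonal to all multiples of the $v_i^2$ and the $y_u^2$. Working down from the top degree shows that every polynomial of degree at most $k$ is congruent modulo $\mathcal J_k$ to a reduced one of degree at most $k$.

**Lemma 7.3.** *If $F$ is reduced and has degree at most $k$, then $\|F\|\le n^{Ck^2}\|F\|_{\mathcal L}$.*

*Proof.* Fix $j\le k$. For $f(v,x)\in\mathcal P_j$, let $f^{[j]}$ be the degree-$j$ part of its multilinear form, and define
$$\ell(f)=\big(F_j,\ f^{[j]}(v,\mathbf dv)\big).$$
The functional $\ell$ vanishes on $\mathcal P_{j-1}$. Since $F$ is reduced, it also vanishes on $(x_u-y_u)\mathcal P_{j-1}$. Its norm is at most $n^{Ck}\|F_j\|$, and $\ell(F_{\le j})=\|F_j\|^2$.

View $\ell$ as a vector supported on level $j$. By Lemma 4.2, $\mathsf M_j^{-1}\ell=U_jQ_j^{-1}\ell$, and entry $I$ of $Q_j^{-1}\ell$ is the value of $\ell$ on (5). Only the terms with $a+b=j$ matter, and in them only the leading part $(s^\top X^{-1}z)^a/a!$ of $G_{s,a}$. Modulo $x-\mathbf dv$, equation (3) becomes
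$$s^\top X^{-1}z\equiv s_v\cdot v+\frac{(s_x-\zeta\mathbf ds_v)\cdot\mathbf dv}{1+\zeta}.$$
The pole at $\zeta=1$ has disappeared. So $\psi=(1+\zeta)^j(Z_*\mathsf M_j)^{-1}\ell$ satisfies $|\psi|_T\le n^{Ck}\|F_j\|$.

Apply (1) to $Z_*\mathsf M_j\psi=(1+\zeta)^j\ell$, pair with $F_{\le j}$, and use Cauchy–Schwarz for $\mathcal L$. This gives
$$\|F_j\|\le n^{Ck}\big(\|F_{\le j}\|_{\mathcal L}+2^{-T}\|F\|\big).$$
Also $\|F_{\le j}\|_{\mathcal L}\le\|F\|_{\mathcal L}+n^{Ck}\sum_{i>j}\|F_i\|$. Downward induction on $j$ yields $\|F\|\le n^{Ck^2}(\|F\|_{\mathcal L}+2^{-T}\|F\|)$. The last term can be absorbed into the left side. ∎

*Proof of Theorem 1.2.* On polynomials in $v$ of degree at most $2k$, let $\mathcal L'=\mathcal L\circ(1-\Pi)$, where $\Pi$ is the orthogonal projection onto $\mathcal J_{2k}$. Then $\mathcal L'$ satisfies every PAP constraint exactly. By Lemma 7.2, $\|\mathcal L'-\mathcal L\|\le\eta n^{Ck}$.

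Let $f$ have degree at most $k$, and let $F$ be a reduced polynomial congruent to it modulo $\mathcal J_k$. Then $f^2-F^2\in\mathcal J_{2k}$. By Lemma 7.3,
$$\mathcal L'(f^2)=\mathcal L'(F^2)\ge\big(n^{-Ck^2}-\eta n^{Ck}\big)\|F\|^2.$$
The coefficient is positive when $C_2$ is large. The constant $1$ is reduced, so $\mathcal L'1>0$. Thus $\mathcal L'/\mathcal L'1$ is a feasible solution of degree $2k$. ∎

## 8 Open Problems

At degree $\delta n$, Theorem 1.1 places the gain over the spectral constant between $c\delta^{2/3}$ and $C(\delta\log(2/\delta))^{1/3}$. We have not determined the correct exponent.

For $m=n^{2-\varepsilon}$, our approximate PAP solutions have degree about $n^\varepsilon/\log n$, while the exact ones have degree $n^\delta$ for any $\delta<\varepsilon/3$. We expect exact solutions to exist at degree $n^{\varepsilon-o(1)}$.

The conjecture of [GJJPR20] on MaxCut in random regular graphs is not addressed here.
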